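# Counting monster potentials and quantum KdV opers with Calogero–Moser pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the weak Bazhanov–Lukyanov–Zamolodchikov conjecture: there are at most p(N) monster potentials with N poles, and exactly p(N) for generic parameters. More generally, for every r ≥ 2, the Feigin–Frenkel quantum KdV opers of type sl_r and level N are generically counted by the (r−1)-coloured partitions of N. We realise these operators as zeros of a section of a vector bundle on a Calogero–Moser space, and count the zeros on a Hilbert scheme.

## 1. Introduction

### The problem

Bazhanov, Lukyanov and Zamolodchikov [BLZ] conjectured that the level $N$ states of quantum KdV correspond to the *monster potentials*
$$x^{2\alpha}+\frac{L}{x^2}-2\frac{d^2}{dx^2}\sum_{i=1}^N\log(x^{2\alpha+2}-z_i).$$
Here the $z_i$ are distinct and nonzero, and satisfy the trivial monodromy equations
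$$\sum_{j\ne i}\frac{z_i\big(z_i^2+(3+\alpha)(1+2\alpha)z_iz_j+\alpha(1+2\alpha)z_j^2\big)}{(z_i-z_j)^3}-\frac{\alpha z_i}{4(1+\alpha)}+\Delta=0,\tag{1}$$
with $\Delta=(4L+1-4\alpha^2)/(16(\alpha+1))$. The *weak BLZ conjecture* [CM, Conjecture 1.1] says that, up to permutations, (1) has at most $p(N)$ solutions for all $\alpha>0$ and all $L$, and exactly $p(N)$ generically.

Feigin and Frenkel [FF] extended the correspondence to other Lie algebras, and Masoero and Raimondo [MR1, MR2] made their opers explicit. We use the scalar form of the $\mathfrak{sl}_r$ opers. Fix $r\ge2$ and $N\ge1$, and put
$$\mathcal B=(\mathbb C\setminus\{0,1\})\times\mathbb C^r\ni(k,e),\qquad \rho(s)=\prod_{a=1}^r(s-e_a)=\sum_l\rho_ls^l,\qquad D=z\frac d{dz}.$$

**Definition.** An *oper of level $N$* is an operator
$$H=\rho(D)-z+\sum_{l=0}^{r-2}c_l(z)D^l$$
with the following properties.

- The $c_l$ are rational, vanish at $0$, are bounded at $\infty$, and have poles only at $N$ distinct points $z_1,\dots,z_N\in\mathbb C^*$.
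- Each $z_i$ is a regular singular point with exponents $-1,1,2,\dots,r-2,r$ (for $r=2$, the exponents are $-1,2$).
- The equation $H\psi=\lambda z^k\psi$ has trivial monodromy at each $z_i$ for every $\lambda\in\mathbb C$.

Our $k$ is $1-\hat k$ in [MR1]. Conjugation by a power of $z$ translates all the $e_a$ equally, so their sum can be normalised at will. The predicted number of opers is the dimension $d=p_{r-1}(N)$ of level $N$ of a $\mathcal W_r$ Verma module, where
$$\sum_N p_{r-1}(N)t^N=\prod_{n\ge1}(1-t^n)^{-(r-1)}.$$

### Previous results

Conti and Masoero [CM] studied (1) as $L\to\infty$. They reduced the conjecture to a perturbation problem at the roots of each Wronskian of Hermite polynomials. Their analysis allows a multiple root only at the origin and of multiplicity at most 6. As they note, this leaves $N\ge10$ open. Felder and Veselov [FV] identified the limiting harmonic potentials with torus fixed points in Calogero–Moser space, and proved a conjecture of [CM] on the linearised problem.

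At $\alpha=1$, Masoero and Ruzza [MRu] proved completeness of the ODE/IM correspondence and counted the monster potentials that arise from Darboux transformations. In higher rank, the count was obtained for $N=1$ in [MR1]. For $r=3$ and general $N$ it is conjectured in [MR2].

### New results

**Theorem A.** For every $(k,e)\in\mathcal B$ there are at most $d$ opers of level $N$. On a nonempty Zariski open subset of $\mathcal B$ there are exactly $d$.

**Corollary B.** The weak BLZ conjecture holds for all $N$. The upper bound holds for all complex $\alpha\ne0,-1$ and all $L$.

We also obtain an exact count that allows poles to collide. Let $\mathcal C$ be the $2N$-dimensional trigonometric Calogero–Moser space of matrix pairs $(Z,P)$, defined in §3.

**Theorem C.** For $(k,e)\in\mathcal B$, the opers of level $N$ correspond bijectively to those zeros of an explicit section $\xi$ of a rank $2N$ bundle on $\mathcal C$ at which $Z$ has simple spectrum. The section has finitely many zeros, of total multiplicity at most $d$. Equality holds unless
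$$e_a-e_b=m-nk\quad\text{for some }a\ne b\text{ and integers }m,n\ge1,\ mn\le N.\tag{2}$$

For $r=2$, condition (2) is the vanishing of the Kac determinant at level $N$.

The eigenvalues of $Z$ are the poles $z_i$. The other matrix solves a different system.

**Theorem D.** For every oper, each root $x$ of $q(s)=\det(s-P)$ satisfies
$$\rho(x+1)\,q(x+1)q(x-k)q(x+k-1)+\rho(x+k)\,q(x-1)q(x+k)q(x-k+1)=0.$$

These are Litvinov's Bethe equations [L] at trivial twist, with denominators cleared. Feigin, Jimbo and Mukhin [FJM] asked for a direct bijection between the two systems. Theorem D gives an explicit map, but we do not prove it bijective. We also do not identify spectral determinants with eigenvalues of $Q$-operators.

### Method

Rothstein [R], extending Wilson [W], wrote the Baker functions of Darboux transforms of the Bessel operator $x^{-r}\rho(D)$ through resolvents of a Calogero–Moser pair. In his formulas $\rho$ enters through its divided differences evaluated on matrices, and a transformation of differential operators becomes an explicit matrix expression. We apply this idea to the trivial monodromy condition for $z^{-k}(\rho(D)-z)$.

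The resulting matrix equation remains regular when poles collide. The large momentum limit of [CM] becomes a degeneration to a Hilbert scheme, where all zeros are nondegenerate (§5). To see that the poles are generically distinct, we show that a permanently multiple pole would have to reach $z=0$. We then classify the clusters that can do so (§§6–7).

## 2. Trivial monodromy

For $c\in\mathbb C$ put $V(c)=\mathbb C\,(t^{-1}+c)+t\,\mathbb C[[t]]$. Let $E=\{-1,1,\dots,r-2,r\}$.

**Lemma 1.** Let $\mathcal L$ be a differential operator of order $r$, meromorphic at $t=0$, whose leading coefficient is holomorphic and nonzero there. The following are equivalent.

1. The point $0$ is regular singular with exponents $E$, and $\mathcal L-\lambda$ has trivial monodromy for all $\lambda$.
2. $\mathcal LV(c)\subset V(c)$ for some $c$.

The number $c$ is unique.

*Proof.* The set $S=\{-1,1,2,\dots\}$ of orders of elements of $V(c)$ is the disjoint union of the sets $\epsilon+r\mathbb Z_{\ge0}$, $\epsilon\in E$.

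Assume (1). For a solution $t^{-1}+c+\cdots$, the coefficient of $t^{-r}$ in the equation determines $c$, because $0$ is not an exponent. This coefficient does not involve $\lambda$, since $r\ge2$. So all solutions, for all $\lambda$, lie in one $V(c)$.

For distinct $\lambda_1,\dots,\lambda_n$, the sum of the solution spaces is the $rn$-dimensional kernel of $\prod(\mathcal L-\lambda_i)$. Its orders must be the $rn$ exponents $\epsilon+ri$, $0\le i<n$. The span of all solutions is therefore $t$-adically dense in $V(c)$. It is $\mathcal L$-stable, so (2) follows.

Assume (2). Write $\mathcal Lt^n=I(n)t^{n-g}+\cdots$ with $I$ a nonzero polynomial. Then $g\ge r$, and $g=r$ is the Fuchs condition. For large $n$, the operator $\mathcal L-\lambda$ maps $t^n\mathbb C[[t]]$ bijectively onto $t^{n-g}\mathbb C[[t]]$. Hence its kernel in $V(c)$ has dimension at least $g$.

Thus $g=r$ and all solutions lie in $V(c)$. This gives trivial monodromy and determines $c$. For $\epsilon\in E$ we have $\epsilon-r\notin S$, so $I(\epsilon)=0$. ∎

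At $z_i$ we use $t=\log(z/z_i)$ and $\mathcal L=z^{-k}H$. Condition (2) of the lemma then reads $HV(c)\subset V(c+k)$.

## 3. The bundle and the section

Consider $\hbar\in\mathbb C$, matrices $Z\in GL_N$ and $P\in\mathfrak{gl}_N$, a column $v$ and a row $w$, such that
$$P-Z^{-1}PZ=\hbar+vw\tag{3}$$
and $v$ is cyclic for $(Z,P)$. Let $\mathcal M$ be the quotient by $GL_N$. With $Y=Z^{-1}P$, equation (3) is $[Z,Y]=\hbar+vw$. We use the following standard facts [N, Chapters 1–3; W].

- The action is free. The variety $\mathcal M$ is irreducible, and smooth of relative dimension $2N$ over the $\hbar$-line.
- The map $\mathcal M\to\operatorname{Spec}\mathcal O(\mathcal M)$ is proper, and is an isomorphism over $\hbar\ne0$.
- At $\hbar=0$ we have $w=0$, and the fibre is $\operatorname{Hilb}^N(\mathbb C^*\times\mathbb C)$.

The fibre at $\hbar=1$ is $\mathcal C$. There, taking traces in (3) shows that $v$ is automatically cyclic, and that no nonzero $(Z,P)$-invariant subspace is killed by $w$.

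Where $Z$ has simple spectrum we have coordinates, unique up to permutation:
$$Z=\operatorname{diag}(z_i),\quad v_i=1,\quad w_i=-\hbar,\quad P_{ii}=y_i,\quad P_{ij}=-\frac{\hbar z_i}{z_i-z_j}.\tag{4}$$

Put
$$Q=P-vw=Z^{-1}PZ+\hbar,\qquad \tilde P=P+k\hbar.$$
To a quadruple $\zeta=(A,B,\dot v,\dot w)$ attach the block matrices
$$\mathbf Z=\begin{pmatrix}Z&ZA\\0&Z\end{pmatrix},\quad \mathbf P=\begin{pmatrix}\tilde P&B\\0&P\end{pmatrix},\quad \mathbf v=\begin{pmatrix}v&\dot v\\0&v\end{pmatrix},\quad \mathbf w=\begin{pmatrix}w&\dot w\\0&w\end{pmatrix}.$$
Call $\zeta$ a *cocycle* if these satisfy (3), that is, if
$$B-Z^{-1}BZ-(Q+k\hbar)A+AQ-v\dot w-\dot vw=0.\tag{5}$$
Conjugating the block diagonal data by $\left(\begin{smallmatrix}1&G\\0&1\end{smallmatrix}\right)$ gives the *coboundaries*
$$\partial G=(G-Z^{-1}GZ,\ \tilde PG-GP,\ -Gv,\ wG).$$

**Lemma 2.** Cocycles modulo coboundaries form a vector bundle $\mathcal E$ of rank $2N$ on $\mathcal M\times\mathcal B$. At $\hbar=0$ it is the tangent bundle of the Hilbert scheme.

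*Proof.* If $\partial G=0$, then $\ker G$ is $(Z,P)$-invariant and contains $v$, so $G=0$.

Suppose $M$ is trace-orthogonal to all values of the left side of (5). Then $MZ=ZM$, $QM=M(Q+k\hbar)$ and $Mv=0$. Again $\ker M$ is invariant and contains $v$, so $M=0$.

Thus both linear maps have maximal rank, and the quotient has rank $(2N^2+2N)-2N^2$. At $\hbar=0$, equation (5) is the linearisation of (3), and the coboundaries form the tangent space to the orbit. ∎

This is a version of the Ext bundle of Carlsson and Okounkov [CO].

For matrices $M,M'$ write $\rho[M,M']=\sum_l\rho_l\sum_{a+b=l-1}M^aM'^b$. Set
$$T=\rho[\tilde P,Q],\qquad A_\rho=\sum_l\rho_l\sum_{a+b=l-1}\tilde P^a\,vw\,Q^b,$$
$$\xi_\rho=\big(A_\rho,\ 0,\ -\rho(\tilde P)v,\ w\rho(Q)+wA_\rho\big),\qquad \eta=(0,(k-1)Z,0,0).$$
Both $\xi_\rho$ and $\eta$ are cocycles. For $\xi_\rho$, use $Q+k\hbar=\tilde P-vw$ and $\tilde PA_\rho-A_\rho Q=\rho(\tilde P)vw-vw\rho(Q)$.

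Substituting $vw=\tilde P-Q-k\hbar$ gives $A_\rho=\rho(\tilde P)-\rho(Q)-k\hbar T$. Therefore the cocycle
$$\xi=\hbar^{-1}\big(\xi_\rho-\partial(\rho(\tilde P))\big)+\eta$$
extends regularly to $\hbar=0$. Explicitly,
$$\xi=\Big((k-1)\rho[Q+(k-1)\hbar,Q]-kT,\ \ (k-1)Z-k\rho(\tilde P),\ \ 0,\ \ -kwT\Big).\tag{6}$$
We regard $\xi$ as a section of $\mathcal E$. At $\hbar=0$ it is the vector field on the Hilbert scheme induced by
$$\theta=-z\rho'(y)\,\partial_z+\big((k-1)z-k\rho(y)\big)\,\partial_y.\tag{7}$$

## 4. Opers are zeros of the section

In this section $\hbar=1$. Put $R=z(z-Z)^{-1}$ and $\phi=(s-P)^{-1}v$, and define
$$\kappa(z,s)=1+wR\phi,\qquad \psi=z^s\kappa(z,s),\qquad \tilde\psi=z^s\kappa(z,s-k).$$
With $q(s)=\det(s-P)$, we have
$$\kappa(0,s)=1,\qquad \kappa(\infty,s)=\frac{\det(s-Q)}{q(s)}=\frac{q(s-1)}{q(s)}.\tag{8}$$
For a cocycle $\zeta$, let $\kappa_\zeta$ be the upper right entry of $\mathbf w\,z(z-\mathbf Z)^{-1}(s-\mathbf P)^{-1}\mathbf v$:
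$$\kappa_\zeta=\big(\dot w+w(R-1)A\big)R\phi+wR(s-\tilde P)^{-1}(B\phi+\dot v).\tag{9}$$

**Lemma 3.** A cocycle $\zeta$ is a coboundary if and only if $\kappa_\zeta=0$.

*Proof.* Conjugation does not change $\kappa_\zeta$, so it vanishes on coboundaries.

Conversely, if $\kappa_\zeta=0$, then all the matrices $\mathbf w\mathbf Z^a\mathbf P^b\mathbf v$ are diagonal. Using $\mathbf{PZ}=\mathbf{ZP}-\mathbf Z-\mathbf{Zvw}$ and induction on length, $\mathbf wW\mathbf v$ is diagonal for every word $W$ in $\mathbf Z,\mathbf P$.

So the invariant subspace generated by the second column of $\mathbf v$ is killed by the first row of $\mathbf w$. Its intersection with $\mathbb C^N\oplus0$ is invariant and killed by $w$, hence zero. It projects onto the second summand, because $v$ is cyclic. It is therefore a graph $\{(-Gu,u)\}$. The properties just listed say that $\zeta=\partial G$. ∎

Let $J$ be the space of rational functions that vanish at $0$ and are regular on $\mathbb P^1\setminus\operatorname{spec}Z$. Let $\mathcal D=\sum_lJD^l$.

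**Lemma 4.** There is an operator $H_\rho$, with $H_\rho-\rho(D)\in\mathcal D$ of order less than $r$, such that
$$H_\rho\psi=\rho(s)\tilde\psi+z^s\kappa_{\xi_\rho}.\tag{10}$$
Even locally in $z$, it is the only differential operator, independent of $s$, that sends $\psi$ to $\rho(s)\tilde\psi+z^sO(1/s)$ as $s\to\infty$. Its coefficients are universal polynomials in $k$, $e$, the coefficients of $\kappa$ in powers of $1/s$, and their $D$-derivatives.

*Proof.* We have $DR=R-R^2$ and
$$R-R^2-QR+RP=RvwR.$$
To check the second identity, multiply on both sides by $R^{-1}=1-Z/z$ and use $ZQ=PZ+Z$. Hence $\Phi=z^sR\phi$ satisfies
$$\psi=z^s+w\Phi,\qquad D\Phi=Q\Phi+Rv\,\psi.$$
By induction, $s^lz^s\equiv D^l\psi-wQ^l\Phi$ modulo $\mathcal D\psi$, and the omitted operator has order less than $l$. Insert this in
$$\rho(s)\tilde\psi=\rho(s)z^s+wR\,\rho[\tilde P,s]\,v\,z^s+z^swR(s-\tilde P)^{-1}\rho(\tilde P)v.$$
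Modulo operators in $\mathcal D$ of order less than $r$ applied to $\psi$, we get
$$\rho(s)\tilde\psi\equiv\rho(D)\psi-w\rho(Q)\Phi-wRA_\rho\Phi+z^swR(s-\tilde P)^{-1}\rho(\tilde P)v.$$
By (9), the right side is $\rho(D)\psi-z^s\kappa_{\xi_\rho}$. This proves (10).

Since $D^l\psi=z^s(s^l+O(s^{l-1}))$, comparing the nonnegative powers of $s$ determines the coefficients of the operator recursively. This proves the remaining assertions. ∎

Now suppose $Z$ has simple spectrum, and use the coordinates (4). At $z_i$ put $V_i=V(y_i+\frac12)$ and $\tilde V_i=z^kV_i$. A series $F=F_{-1}t^{-1}+F_0+\cdots$ lies in $\tilde V_i$ exactly when
$$\ell_i(F):=F_0-(y_i+k+\tfrac12)F_{-1}=0.$$
Since $z/(z-z_i)=t^{-1}+\frac12+O(t)$, for a constant $\gamma$ and a constant vector $u$ we have
$$\ell_i\big(z^s(\gamma+wRu)\big)=z_i^s\big(\gamma v-(s-\tilde P)u\big)_i.\tag{11}$$
In particular $\tilde\psi\in\tilde V_i$, and so $\psi\in V_i$. Every element of $J$ with at most simple poles has the form $wRu$. Thus (11) also gives:

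**(U)** If $s\notin\operatorname{spec}\tilde P$, $z^{-s}F\in J$, and $F\in\tilde V_i$ for all $i$, then $F=0$.

**Proposition 5.** The assignment $H=H_\rho-z$ is a bijection from the zeros of $\xi$ in $\mathcal C$ at which $Z$ has simple spectrum to the opers of level $N$.

*Proof.* The function $z\psi$ lies in $V(y_i+\frac32)$, and its coefficient of $t^{-1}$ is $-z_i^s(Z\phi)_i$. By (9) and (11),
$$\ell_i(-z\psi)=-(k-1)z_i^s(Z\phi)_i=\ell_i(z^s\kappa_\eta).$$
Since $\kappa_\xi=\kappa_{\xi_\rho}+\kappa_\eta$, equation (10) gives
$$(H_\rho-z)\psi\equiv z^s\kappa_\xi\pmod{\tilde V_i}.\tag{12}$$

Let $H$ be an oper. Lemma 1 gives unique $y_i$ with $HV_i\subset\tilde V_i$, and hence a point (4). By (12), the function $(H-H_\rho+z)\psi+z^s\kappa_\xi$ lies in every $\tilde V_i$. By (U), it vanishes. Since $\kappa_\xi=O(1/s)$, we get $H=H_\rho-z$ and $\kappa_\xi=0$. By Lemma 3, the point is a zero of $\xi$.

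Conversely, suppose $\kappa_\xi=0$ and put $H=H_\rho-z$. Then $H\psi\in\tilde V_i$ for all large $s$. For $l=-1,1,2,\dots$, the coefficient of $t^l$ in $z_i^{-s}\psi=e^{st}\kappa$ is
$$\frac{l}{(l+1)!}s^l+O(s^{l-1}).$$
These functions of $s$ are linearly independent. So the series $\psi(\cdot,s)$ span a dense subspace of $V_i$, and $HV_i\subset\tilde V_i$. Lemma 1 gives the exponents and the trivial monodromy.

Finally, the exponents sum to $0+1+\dots+(r-1)$. So the coefficient of $D^{r-1}$ in $H_\rho-\rho(D)$ has no poles. It lies in $J$, so it is zero. ∎

## 5. Counting the zeros

Give $Z$ degree $r$, give $P,w,\hbar,e_a$ degree $1$, and give $v,k$ degree $0$. The equation $\xi=\partial G$ is homogeneous, with $\deg G=r-1$. For $\hbar\neq0$, scaling identifies the zeros over $(\hbar,k,e)$ with those over $(1,k,e/\hbar)$, and multiplies $Z$ by $\hbar^{-r}$.

We first enlarge the space to allow $\det Z=0$. Let $\mathcal R\subset\mathcal O(\mathcal M)$ be the graded subring of functions which, in the coordinates (4), belong to $\mathbb C[\hbar,z_i,y_i,(z_i-z_j)^{-1}]$. It contains the traces of all words in $Z$ and $P$, and $\mathcal O(\mathcal M)=\mathcal R[1/\det Z]$. At a point of $\operatorname{Spec}\mathcal R$, the eigenvalues of $Z$ mean the roots of $\det(z-Z)\in\mathcal R[z]$.

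**Lemma 6.** We have $\mathcal R/\hbar\mathcal R=\mathbb C[z_i,y_i]^{S_N}$. The ring $\mathcal R$ is nonnegatively graded, and is finite over $\mathbb C[\hbar,\operatorname{tr}Z^a,\operatorname{tr}P^a:1\le a\le N]$.

Consequently, on a subset of $\mathcal C$ where the spectra of $Z$ and $P$ are bounded, the trace of each word in $Z,P$ is bounded. If $|\det Z|$ is also bounded away from zero, the subset is relatively compact.

*Proof.* The regular functions on the Hilbert scheme are $\mathbb C[z_i^{\pm1},y_i]^{S_N}$. So the restriction of an element of $\mathcal R$ to $\hbar=0$ is a symmetric polynomial. The restrictions of the traces $\operatorname{tr}Z^aP^b$ generate all such polynomials. The fibre $\hbar=0$ is reduced, so the kernel of restriction is $\hbar\mathcal R$.

A nonzero homogeneous element is a power of $\hbar$ times an element with nonzero restriction. So all degrees are nonnegative, and $\mathcal R_0=\mathbb C$. Finiteness holds modulo $\hbar$, and follows in general from the graded Nakayama lemma. The last assertions follow from integrality and the fact that $\mathcal C$ is affine. ∎

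For $a,b\ge0$, let $E_{ab}$ be $-\hbar^{-1}$ times the upper right entry of $\mathbf w\mathbf Z^a\mathbf P^b\mathbf v$, formed with the cocycle (6). The first row $(w,-kwT)$ of $\mathbf w$ vanishes at $\hbar=0$, so $E_{ab}$ is regular. By (4), it is a homogeneous element of $\mathcal R[k,e]$, and
$$E_{ab}\big|_{\hbar=0}=\sum_{i=1}^N\Big(\big(\theta-k\rho'(y)\big)z^ay^b\Big)(z_i,y_i).\tag{13}$$
Let $\mathcal Y\subset\operatorname{Spec}\mathcal R\times\mathcal B$ be the common zero locus of the $E_{ab}$. It contains all zeros of $\xi$ with $\hbar\ne0$.

**Lemma 7.** At a point of $\mathcal Y$ with $\hbar=0$, every pair $(z_i,y_i)$ satisfies
$$\rho'(y_i)=0,\qquad (k-1)z_i=k\rho(y_i).\tag{14}$$
The map $(\hbar,k,e):\mathcal Y\to\mathbb C\times\mathcal B$ is finite.

*Proof.* By (13), the sum $\sum_i(\theta F-k\rho'F)(z_i,y_i)$ vanishes for every polynomial $F$. The first jets of $F$ at distinct points can be prescribed independently. So $\theta$ and $k\rho'$ vanish at each $(z_i,y_i)$, which gives (14).

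If also $e=0$, then (14) forces $z_i=y_i=0$. So the elements of $\mathcal R$ of positive degree are nilpotent in $\mathcal O(\mathcal Y)/(\hbar,e)$. This quotient is therefore finite over $\mathbb C[k,k^{-1},(k-1)^{-1}]$. Now apply the graded Nakayama lemma. ∎

**Lemma 8.** Suppose $\rho$ and $\rho'$ have simple roots. Then $\xi$ has exactly $d$ zeros on the fibre $\hbar=0$, all nondegenerate.

*Proof.* A zero is an ideal $I$ of colength $N$ with $\theta I\subset I$. Such an ideal is supported at zeros of $\theta$. In $\mathbb C^*\times\mathbb C$ there are $r-1$ of these, given by (14). At each of them the linear part of $\theta$ is
$$\begin{pmatrix}0&-z\rho''(y)\\k-1&0\end{pmatrix},$$
with eigenvalues $\pm\mu\ne0$. By the Poincaré–Dulac theorem there are formal coordinates in which
$$\theta=f_1(x_1x_2)\,x_1\partial_{x_1}-f_2(x_1x_2)\,x_2\partial_{x_2},\qquad f_1(0)=f_2(0)=\mu.$$
On each finite jet space, the semisimple part of $\theta$ is $\theta_0=\mu(x_1\partial_{x_1}-x_2\partial_{x_2})$.

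A $\theta$-stable ideal of finite colength is thus $\theta_0$-stable, and so is generated by $\theta_0$-eigenvectors. Each eigenvector is a monomial times a unit of $\mathbb C[[x_1x_2]]$, so the ideal is monomial. Conversely, monomial ideals are $\theta$-stable. The zeros are therefore indexed by $(r-1)$-tuples of partitions of total size $N$.

Up to sign, the linearisation at $I$ is the action of $\theta$ on $\operatorname{Hom}(I,\mathcal O/I)$. Its eigenvalues are those of $\theta_0$. By the tangent weight formula at a monomial ideal [N, Chapter 5], they are $\pm\mu h$, where $h$ runs over the hook lengths. None of them is zero. ∎

**Proposition 9.** Take $\hbar=1$.

(a) For generic $(k,e)$, the section $\xi$ has exactly $d$ zeros, all nondegenerate.

(b) For every $(k,e)\in\mathcal B$, it has finitely many zeros, of total multiplicity at most $d$.

(c) For every $k\ne0,1$ there is a sequence of values of $e$ along which all eigenvalues of $Z$, at all points of $\mathcal Y$ over $(1,k,e)$, tend to infinity.

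*Proof.* Fix $k_0\ne0,1$, and fix $e^0$ as in Lemma 8. Consider points of $\mathcal Y$ whose parameters tend to $(0,k_0,e^0)$. By Lemma 7 they have a convergent subsequence, and by (14) its limit has $\det Z\ne0$. Scaling gives (c), with $e=e^0/\hbar$.

If these points are zeros of $\xi$ with $\hbar\ne0$, properness gives a subsequence converging in $\mathcal M$. Its limit is one of the zeros in Lemma 8. By the implicit function theorem, there are exactly $d$ zeros, all nondegenerate, for all parameters near $(0,k_0,e^0)$ with $\hbar\ne0$. After scaling, this constructible property holds on a Euclidean open subset of $\mathcal B$. This proves (a).

Finiteness in (b) follows from Lemma 7. Locally, $\xi$ consists of $2N$ equations in $2N$ variables. The multiplicity of an isolated zero is therefore conserved under small changes of the parameters, and (a) gives the bound. ∎

## 6. Poles that tend to the origin

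From now on $\hbar=1$. Call $(k,e)$ *tame* if $k\notin\mathbb Q$ and at most one pair $a<b$ has $e_a-e_b\in\Lambda:=\mathbb Z+k\mathbb Z$.

A Calogero–Moser point of any size $M\ge1$ is *null for $\rho$* if $\kappa_{\xi_\rho}=0$. By Lemma 4, this holds exactly when some differential operator sends $\psi$ to $\rho(s)\tilde\psi$. The name reflects the expected link with null vectors, discussed in [CM, §2].

**Lemma 10.** Suppose $(k,e)$ is tame, and take a null point of size $M$. There are $\pi\in\mathbb C$ and integers $m,n\ge1$ with $M=mn$ such that the following hold.

(a) The numbers $\pi+m$ and $\pi+nk$ are roots of $\rho$.

(b) The function $\rho^+(s)=\rho(s)\kappa(\infty,s-k)/\kappa(\infty,s)$ is the polynomial obtained from $\rho$ by replacing these two roots with $\pi$ and $\pi+m+nk$.

(c) For some $\gamma\ne0$ we have $\det(x-Z^{-1})=\det(x^m-\gamma C)$, where
$$C_{b'b}=\frac{\gamma_b}{(b'-b)k-m},\qquad \gamma_b=\prod_{l=1}^b\frac{\rho(\pi+lk)}{\rho(\pi+m+lk)},\qquad 0\le b,b'<n.\tag{15}$$

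*Proof.* Letting $z\to\infty$ in $z^{-s}H_\rho\psi=\rho(s)\kappa(z,s-k)$ shows that $\rho^+$ is a polynomial. Write $[f]$ for the divisor of zeros of $f$, and $\tau_c$ for translation by $c$. By (8),
$$[\rho^+]-[\rho]=(1-\tau_1)(1-\tau_k)[q].$$

Restrict this divisor to a coset of $\Lambda\cong\mathbb Z^2$ that meets $[q]$. The result is a nonzero finite array whose row and column sums vanish. Each positive entry has a negative entry in its row and another in its column. Negative entries occur only at roots of $\rho$.

By tameness, there is only one such coset, and it has exactly two negative entries, both equal to $-1$. The positive entries are then the other two corners of the rectangle that they span. Dividing by $(1-\tau_1)(1-\tau_k)$ and using $[q]\ge0$, we obtain (a) and (b). We also find that $P$ has the simple eigenvalues
$$\pi+a+bk,\qquad 0\le a<m,\quad 0\le b<n.$$
Let $f_{a,b}$ be corresponding eigenvectors.

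Put $X=Z^{-1}$ and $u=wX$. By Lemma 3, $\xi_\rho=\partial G$ for some $G$. Since $QX=X(P+1)$, this says
$$\tilde PG=GP,\qquad Gv=\rho(P+k)v,\qquad uG=u\rho(P+1),$$
$$GX-XG=\sum_l\rho_l\sum_{i+j=l-1}\tilde P^i\,vu\,(P+1)^j.\tag{16}$$
The first equation gives $Gf_{a,b}=g_{a,b}f_{a,b-1}$ for some scalars $g_{a,b}$. Here and below, terms with an index out of range are zero. The next two equations give
$$g_{a,b}v_{a,b}=\rho(\pi+a+bk)\,v_{a,b-1}\qquad(1\le b\le n),\tag{17}$$
$$g_{a,b}u_{a,b-1}=\rho(\pi+a+1+bk)\,u_{a,b}\qquad(0\le b<n).\tag{18}$$
The only roots of $\rho$ in $\pi+\Lambda$ are those in (a). Descending induction on $b$ in (17) gives $v_{a,b}=0$ for $a\ne0$. Ascending induction in (18) gives $u_{a,b}=0$ for $a\ne m-1$.

Equation (3) reads $PX-X(P+1)=vu$. Since $X$ is invertible, we may normalise the basis so that
$$Xf_{a,b}=f_{a+1,b}\quad(a<m-1),\qquad Xf_{m-1,b}=\sum_{b'}\frac{v_{0,b'}\,u_{m-1,b}}{(b'-b)k-m}\,f_{0,b'}.$$
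Invertibility also shows that all $v_{0,b}$ and $u_{m-1,b}$ are nonzero.

The right side of (16) kills $f_{a,b}$ for $a<m-1$. Hence $g_{a,b}$ is independent of $a$. Eliminating it from (17) and (18) gives, for $1\le b<n$,
$$\rho(\pi+m+bk)\,v_{0,b}u_{m-1,b}=\rho(\pi+bk)\,v_{0,b-1}u_{m-1,b-1}.$$
So $X$ is block cyclic, and its corner block is conjugate to $\gamma C$ with $\gamma=v_{0,0}u_{m-1,0}$. This proves (c). ∎

**Lemma 11.** Fix $m,n\ge1$. At a generic point of the hyperplane $e_1-e_2=m-nk$, with $\pi=e_1-m$, the matrix $C$ has distinct nonzero eigenvalues.

*Proof.* It suffices to find one such point. Take $\rho(s)=(s-m)(s-nk)(s+1)^{r-2}$ and let $k\to0$. The $l$-th factor in (15) tends to $(m+1)^{2-r}(n-l)/l$, so every $\gamma_b$ has a positive limit. By Cauchy's formula, the principal minor of $C$ on a set $S$ is
$$\prod_{b\in S}\frac{\gamma_b}{-m}\ \prod_{\substack{b,b'\in S\\ b<b'}}\frac{-(b-b')^2k^2}{m^2-(b-b')^2k^2}.$$
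For sets of a fixed size $j$, the leading coefficients in $k$ all have the same sign. So the $j$-th elementary symmetric function of the eigenvalues has order exactly $j(j-1)$ in $k$. By the Newton polygon, the eigenvalues have the distinct orders $0,2,\dots,2n-2$. ∎

**Lemma 12.** Take a sequence of zeros of $\xi$ with $\det Z\to0$, whose parameters converge to a tame point $(k,e)$. After passing to a subsequence, the eigenvalues of $Z$ converge. Moreover, those that tend to $0$, divided by a common scale, converge to the eigenvalues of $Z$ at a null point for $\rho$.

*Proof.* By Lemma 7, the spectra of $Z$ and $P$ are bounded. Pass to a subsequence on which the eigenvalues of $Z$ converge and split into groups $\nu=1,\dots,l$. We arrange that these groups have scales $t_\nu$ with $t_\nu/t_{\nu+1}\to0$, and that each eigenvalue in group $\nu$, divided by $t_\nu$, has a nonzero limit. In particular $t_1\to0$.

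Decompose $\mathbb C^N$ into the corresponding spectral subspaces of $Z$. Each diagonal block $(Z_\nu/t_\nu,P_{\nu\nu},v_\nu,w_\nu)$ satisfies (3).

*The diagonal blocks converge.* The projector $\Pi$ onto the last block is a polynomial in $Z/t_l$ with bounded coefficients. Apply Lemma 6 to $(Z/t_l,P,v,w)$. It shows that each of the traces $\operatorname{tr}(\Pi P)^a$ and $\operatorname{tr}((1-\Pi)P)^a$ is bounded. So $P_{ll}$ and the complementary diagonal block of $P$ have bounded spectra.

Repeating this on the complementary block, we see that every $P_{\nu\nu}$ has bounded spectrum. By Lemma 6, we may pass to a subsequence and choose bases in which all the rescaled diagonal blocks converge. Let $\kappa^{(\nu)}$ be the function $\kappa$ of the $\nu$-th limit point.

*The functions converge.* Off the diagonal, (3) reads
$$P_{\mu\nu}-Z_\mu^{-1}P_{\mu\nu}Z_\nu=v_\mu w_\nu.$$
So in the limit, $P_{\mu\nu}=v_\mu w_\nu$ for $\mu>\nu$ and $P_{\mu\nu}=0$ for $\mu<\nu$. Consequently the limit of $\phi$ satisfies
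$$(s-P_{\nu\nu})\phi_\nu=g_\nu(s)v_\nu,\qquad g_\nu=1+\sum_{\mu<\nu}w_\mu\phi_\mu.$$
Put $z=t_\nu\hat z$. Then $R$ tends to $1$ on the blocks $\mu<\nu$, and to $0$ on the blocks $\mu>\nu$. Hence
$$\kappa(t_\nu\hat z,s)\to g_\nu(s)\,\kappa^{(\nu)}(\hat z,s),$$
locally uniformly for $\hat z$ outside a finite set and $s$ near $\infty$. Note that $g_1=1$ and $g_2=\kappa^{(1)}(\infty,s)$.

*The limiting equation.* Suppose $t_\nu\to0$. At $z=t_\nu\hat z$ we have
$$\kappa_{\xi_\rho}=-\kappa_\eta=(1-k)\,wR(s-\tilde P)^{-1}Z\phi\to0.$$
Indeed, the limit of $P$ is block lower triangular, so the limit of $wR(s-\tilde P)^{-1}$ is supported on the blocks $\mu\le\nu$. On those blocks $Z\to0$.

By the last assertion of Lemma 4, the operators $H_\rho$ converge in the variable $\hat z$. Taking the limit of (10) with $\nu=1$ shows that the first block is null for $\rho$.

Suppose there were a second block with $t_2\to0$. The same limit would show that it is null for $\rho(s)g_2(s-k)/g_2(s)=\rho^+(s)$. By Lemma 10(b), the parameters of $\rho^+$ are tame, and its only two roots congruent modulo $\Lambda$ differ by $\pm(m+nk)$. Since $k\notin\mathbb Q$, this is not of the form $m'-n'k$ with $m',n'\ge1$. That contradicts Lemma 10(a). So only the first group tends to zero. ∎

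## 7. Proofs of Theorems A and C and Corollary B

Let $\mathcal F\subset\mathcal C\times\mathcal B$ be the zero set of $\xi$, and let $\overline{\mathcal F}$ be its closure in $\mathcal Y\cap\{\hbar=1\}$. Then $\overline{\mathcal F}$ is finite over $\mathcal B$, and $\mathcal F$ is its dense open subset $\det Z\ne0$. Since $\mathcal F$ is locally defined by $2N$ equations, every component has dimension at least $\dim\mathcal B$. So every component of $\overline{\mathcal F}$ maps onto $\mathcal B$.

Call a point of $\mathcal B$ *good* if it is tame and, in case it lies on a hyperplane (2), the corresponding matrix $C$ has distinct nonzero eigenvalues. Call the hypersurfaces $k=\text{const}$ *vertical*. By Lemma 11, the points that are not good lie in a countable union of vertical hypersurfaces and subvarieties of codimension at least two. Hence good points are Zariski dense in every nonvertical irreducible hypersurface.

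**Proof of Theorem C.** By Propositions 5 and 9, only the equality statement remains.

Let $\Sigma\subset\mathcal B$ be the image of $\overline{\mathcal F}\cap\{\det Z=0\}$. It is closed, and is empty or of pure codimension one. By Proposition 9(c), it has no vertical component. By Lemmas 12 and 10, its good points satisfy (2). Therefore all its points satisfy (2).

Over $\mathcal B\setminus\Sigma$ the zero set is proper. So the total multiplicity is locally constant there, and equals $d$ by Proposition 9(a). ∎

**Proof of Theorem A.** The upper bound follows from Theorem C. For generic equality, by Propositions 5 and 9(a), it suffices to show that the discriminant of $\det(z-Z)$ does not vanish identically on any component $W$ of $\overline{\mathcal F}$.

Suppose it does. Let $\widetilde W$ be the normalisation of $W$ in a splitting field of $\det(z-Z)$. The eigenvalues $z_i$ are regular functions on $\widetilde W$, and we may assume that $z_1=z_2$ identically.

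The norm of $z_1$ under the finite map $\widetilde W\to\mathcal B$ is a regular function on $\mathcal B$. Its value at a point is a product of values of $z_1$ on the fibre. By Proposition 9(c), for each fixed $k$ it is an unbounded polynomial in $e$, and hence is nonconstant. Its zero set is thus a nonempty hypersurface without vertical components, and contains a good point.

Over that point choose a point of $\widetilde W$ with $z_1=z_2=0$, and approach it through points with $\det Z\ne0$. By Lemmas 12 and 10(c), along a subsequence the eigenvalues tending to zero have pairwise distinct limits after rescaling. This contradicts $z_1=z_2$. ∎

**Proof of Corollary B.** Take $r=2$ and
$$k=\frac1{1+\alpha},\qquad \rho(s)=s^2-k\Delta-\frac{(1-k)^2}4.$$
The operators with the required poles and exponents are
$$H=\rho(D)-z-\sum_i\Big(\frac{2zz_i}{(z-z_i)^2}+\frac{\beta_iz}{z-z_i}\Big).$$
Near $z_i$, the equation $H\psi=\lambda z^k\psi$ has the form
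$$\psi_{tt}=(2t^{-2}+\beta_it^{-1}+u_0+u_1t+\cdots)\psi.$$
The Frobenius recursion shows that the monodromy is trivial exactly when $u_1-\beta_iu_0+\beta_i^3/4=0$. The coefficient of $\lambda$ in this condition gives $\beta_i=k$. The remaining part is
$$(1-k)z_i-k^2\Delta=\sum_{j\ne i}\frac{z_i\big(k^2z_i^2+(2+3k-2k^2)z_iz_j+(2-3k+k^2)z_j^2\big)}{(z_i-z_j)^3}.$$
After division by $k^2$, this is (1) in the variables $4z_i/k^2$. So the unordered solutions of (1) are exactly the opers of level $N$.

The number of opers is invariant under a common translation of $e_1,e_2$. The generic statement of Theorem A therefore also holds on the slice $e_1+e_2=0$. Since $p_1(N)=p(N)$, the corollary follows. ∎

## 8. Proof of Theorem D

Put $\beta(s)=\kappa(\infty,s)/\kappa(\infty,s+1-k)$. The function
$$F=H\psi(z,s)+\beta(s)\tilde\psi(z,s+1)-\rho(s)\tilde\psi(z,s)$$
lies in every $\tilde V_i$. Moreover $z^{-s}F$ vanishes at $0$, and it is bounded at $\infty$ by the choice of $\beta$. By (U), $F=0$.

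By (8), there is a polynomial $h$ such that
$$\kappa(z,s)=\kappa(\infty,s)\Big(1+\frac{h(s-1)}{z\,q(s-1)}+O(z^{-2})\Big).$$
Let $\rho_\infty(D)$ be the limit of $H+z$ as $z\to\infty$. The coefficient of $z^s$ in the expansion of $F$ at infinity gives
$$\rho_\infty(s)-\frac{h(s-1)}{q(s-1)}+\frac{h(s-k)}{q(s-k)}=\rho(s)\,\frac{q(s)\,q(s-k-1)}{q(s-1)\,q(s-k)}.$$
Clear denominators, and evaluate at $s=x+1$ and $s=x+k$, where $q(x)=0$:
$$-h(x)\,q(x+1-k)=\rho(x+1)\,q(x+1)\,q(x-k),$$
$$h(x)\,q(x+k-1)=\rho(x+k)\,q(x+k)\,q(x-1).$$
Multiply the first equation by $q(x+k-1)$ and the second by $q(x+1-k)$, and add. ∎
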